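\documentclass[12pt, a4paper]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{paralist}
\usepackage[colorlinks]{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ls}[1]{(\!(#1)\!)}
\newcommand{\ps}[1]{[\![#1]\!]}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\val}{val}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{questions}[theorem]{Questions}
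\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Canonical lattices for holonomic microdifferential modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We consider holonomic modules over the ring of microdifferential operators of a complex manifold, with no assumption of regularity.
  Kashiwara and Kawai constructed a global lattice in every regular holonomic module, and Kashiwara and Vilonen raised the question of whether irregular modules have one too.
  We prove that they do, and that the lattice can be chosen functorially.
  To construct it, we describe lattices as modules over an explicit algebra, and take an intermediate extension from the generic points of the support.

  As an application, we deduce the codimension-three conjecture for all holonomic modules, both formal and convergent.
  We also show that the corresponding statement for arbitrary holonomic deformation quantisation modules is false.
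\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a complex manifold, and let $\dot T^*X$ be its cotangent bundle with the zero section removed.
Let $\calE$ be the sheaf of microdifferential operators on $\dot T^*X$, either convergent or formal~\cite{skk}.
A coherent $\calE$-module is holonomic if its support is Lagrangian.
In the convergent case, the regular holonomic modules correspond to microlocal perverse sheaves~\cite{was}, and a long-standing programme is to describe them from the geometry of their support in low codimension~\cite{gmv}.
The programme rests on the \emph{codimension-three conjecture}, which dates from the late 1970s.
It asserts that a holonomic module extends uniquely across any analytic subset of codimension at least three in its support.

Kashiwara and Vilonen~\cite{kv} proved this for the modules that have a global \emph{lattice}.
A lattice is a generating submodule that is coherent over the subring $\calE(0)$ of operators of order at most zero.
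Lattices always exist locally.
Regular holonomic modules have global ones, by a theorem of Kashiwara and Kawai~\cite[Theorem 5.1.6]{kk}.
So do the modules induced from holonomic $\mathcal{D}$-modules, by work of Malgrange~\cite{mal}.
Whether every holonomic $\calE$-module has a global lattice is left open in~\cite[Sections 1 and 2]{kv}, and with it the irregular case of the conjecture.
This paper settles both problems.

Our strategy has a parallel in Bapat's work on perverse sheaves on real hyperplane arrangements~\cite{bap}.
There, the geometric objects are identified with finite modules over an explicit algebra, and restriction to the open stratum becomes an operation on that algebra.
The intermediate extension of an object on the open stratum is then computed algebraically, as an image inside a coinduced module.
Our steps for lattices are similar.
In our case the open restriction is a localisation instead of a truncation by an idempotent, so we use only the half of the recollement formed by the right adjoints.
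This is enough to produce coherent extensions.
The algebra depends on a choice of local coordinates on the cotangent bundle, and the main work is to show that the resulting lattice does not.

The paper contains the following results.
\begin{compactenum}[(1)]
\item Proposition~\ref{prop:dictionary} describes lattices in terms of modules over an explicit algebra $R$.
  Proposition~\ref{prop:extension} constructs the intermediate extension of a lattice given at the generic point.
\item Theorem~\ref{thm:main} equips every holonomic $\calE$-module with a functorial filtration by global lattices.
\item Theorem~\ref{thm:codim-three} proves the codimension-three conjecture for all holonomic $\calE$-modules.
\item Proposition~\ref{prop:dq} shows that a holonomic deformation quantisation module may fail to extend across a subset of arbitrarily large codimension.
\end{compactenum}
As in~\cite[Remark 2.1]{kv}, we always consider $\calE$-modules away from the zero section.

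\subsection*{Attributions}
The idea of defining a lattice by bounding the order of sections at generic points is due to Kashiwara and Kawai~\cite{kk}.
The use of a finite projection of the support comes from~\cite{skk,kv}.
The lattice of a formal connection in Section~\ref{subsec:connections} is that of Deligne~\cite{del} and Malgrange~\cite{mal}, and our construction within a single chart is a version of Malgrange's.
Normalising quantisations by the formal adjoint is an idea from~\cite{kas96}.
The new ingredient is the comparison of charts in Proposition~\ref{prop:independence}.

\section{Holonomic modules in a chart: an algebraic description}
In this section we fix notation and choose convenient local coordinates.
We then translate the data of a lattice into the data of a module over an algebra $R$.

\subsection{Microdifferential operators and lattices}
We refer to~\cite{skk,kas03} for the facts recalled here.
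Let $\dim X = n+1$, and let $P^*X$ be the projective cotangent bundle.
The sheaf $\calE$ is pulled back from $P^*X$.
Locally, so is every coherent $\calE$-module and every morphism of such modules.
A construction on $P^*X$ that is compatible with restrictions and isomorphisms therefore carries over to open subsets of $\dot T^*X$.
Until Theorem~\ref{thm:main}, we work on $P^*X$.

Write $\calE(k)$ for the sheaf of operators of order at most $k$.
Taking the symbol identifies $\calE(0)/\calE(-1)$ with $\calO_{P^*X}$.
A locally finitely generated $\calE(0)$-submodule of a coherent $\calE$-module is coherent.

Throughout, $\calM$ is a holonomic $\calE$-module and $\Lambda$ is its support, a Legendrian analytic set of pure dimension $n$.
\begin{definition}
  A \emph{lattice} in $\calM$ is a coherent $\calE(0)$-submodule $\calN$ with $\calE\calN = \calM$.
  It is \emph{pure} if no non-zero local section of $\calM/\calN$ has support that is nowhere dense in $\Lambda$.
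\end{definition}
If $\calN$ is a lattice, then $\calN/\calE(-1)\calN$ is a coherent $\calO$-module with support $\Lambda$.
Any other lattice lies locally between $\calE(-k)\calN$ and $\calE(k)\calN$ for some $k$.

\begin{lemma}\label{lem:dense}
  Two pure lattices whose stalks agree on a dense subset of $\Lambda$ are equal.
\end{lemma}
\begin{proof}
  Call them $\calN$ and $\calN'$.
  The image in $\calM/\calN$ of a local section of $\calN'$ has closed support, and this support misses a dense subset of $\Lambda$.
  So the image is zero.
  Thus $\calN' \subset \calN$, and the reverse inclusion follows by symmetry.
\end{proof}

\subsection{Charts}
Let $(x_1,\ldots,x_n,t)$ be coordinates on $\bbC^{n+1}$, and write $\partial_i = \partial/\partial x_i$.
Let $J \subset P^*\bbC^{n+1}$ be the open set on which $\partial_t$ is invertible.
Set
\[
  \hbar = \partial_t^{-1},\qquad \xi_i = \hbar\,\partial_i,\qquad \theta = \tfrac12(t\partial_t + \partial_t t).
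\]
Then $[\theta,\hbar] = \hbar$ and $t = \hbar(\theta + \frac12)$.
The symbols of $x$, $t$ and $\xi$ are coordinates on $J$, in which the contact form is $dt + \sum_i \xi_i\,dx_i$.

A holomorphic volume form on an open subset of $X$ determines a formal adjoint $D \mapsto D^*$.
This is an anti-involution of $\calE$ that preserves orders and acts trivially on $\calE(0)/\calE(-1)$.
For the form $dx\,dt$, the operators $t$, $\xi_i$ and all functions of $x$ are self-adjoint, while $\partial_t$, $\partial_i$ and $\theta$ are skew-adjoint.

\begin{definition}
  A \emph{chart} on an open set $\Omega \subset P^*X$ is a quantised contact transformation from $\Omega$ to an open subset of $J$ that matches the adjoint for some volume form on $X$ with the adjoint for $dx\,dt$.
  The chart is \emph{adapted} if the coordinates $x$ define a finite proper map $\pi\colon \Lambda\cap\Omega \to B$, for an open set $B \subset \bbC^n$.
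\end{definition}

\begin{lemma}\label{lem:charts}
  Every point of $\Lambda$ lies in an adapted chart.
\end{lemma}
\begin{proof}
  This is a form of the generic position lemma~\cite[Corollary 1.6.4]{kk}.
  Choose coordinates on $X$ in which the point is the origin of $J$.
  Since $\Lambda$ is Legendrian, $t$ is locally constant on $\Lambda \cap\{x=\xi=0\}$.
  So the germ of $\Lambda$ maps finitely onto an $n$-dimensional germ in the space with coordinates $(x,\xi)$.
  The projectivised tangent cone of this image has dimension $n-1$.
  For a fixed $(x,\xi)\neq 0$, the symmetric matrices $T$ with $x + T\xi = 0$ form a set that is empty or has codimension $n$.
  Hence for a generic $T$, the origin is isolated in $\Lambda\cap\{x + T\xi = 0\}$.
  The map $x+T\xi$ is then finite on a suitable neighbourhood of the origin in $\Lambda$.

  The operators
  \[
    x + T\xi,\qquad t - \tfrac12\langle T\xi,\xi\rangle,\qquad \partial_1,\ldots,\partial_n,\qquad \partial_t
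  \]
  satisfy the canonical commutation relations.
  They therefore define a unique quantised contact transformation~\cite[Chapter II, Section 3.3]{skk}.
  The first two entries are self-adjoint and the rest are skew-adjoint, so by uniqueness the transformation respects adjoints.
\end{proof}

\subsection{The algebra $R$}
Fix an adapted chart, and restrict $\calM$ to it.
Let $R$ be the sheaf of rings on $B$ generated by $\calO_B$ and the symbols $\hbar, t, \xi_1,\ldots,\xi_n$, with the following relations.
\begin{compactenum}[(R1)]
\item Both $\hbar$ and $t$ commute with $\calO_B$, and $\hbar,\xi_1,\ldots,\xi_n$ commute with one another.
\item For $f \in \calO_B$, we have $[\xi_i,f] = \hbar\,\partial_i(f)$.
\item We have $[t,\hbar] = \hbar^2$ and $[t,\xi_i] = \hbar\xi_i$.
\end{compactenum}
The operators with these names make $\pi_*\calM$ into an $R$-module.
Note that $\pi_*$ is exact.

\begin{proposition}\label{prop:dictionary}
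  Let $\calN$ be a lattice, and let $\calQ = \hbar^{-k}\calN/\hbar^l\calN$ with $k,l\geq 0$.
  Then $\pi_*\calQ$ is coherent over $\calO_B$.
  The map $\calL \mapsto \pi_*(\calL/\hbar^l\calN)$ is a bijection from the lattices between $\hbar^l\calN$ and $\hbar^{-k}\calN$ to the $\calO_B$-coherent $R$-submodules of $\pi_*\calQ$.
\end{proposition}
\begin{proof}
  For any lattice $\calL$, the sheaf $\pi_*(\calL/\hbar\calL)$ is coherent because $\pi$ is finite.
  The same holds for $\pi_*(\calL/(\hbar\calL+\calL_1))$ whenever $\calL_1\subset\calL$ is another lattice.
  Filtering by powers of $\hbar$, we see that $\pi_*(\calL/\calL_1)$ is coherent.
  This proves the first claim, and shows that the map is well-defined.
  It is clearly injective.

  Let $b\in B$, and let $S$ be the product of the rings $\calE(0)_q$ over $q \in \pi^{-1}(b)$.
  Let $I\subset S$ be the two-sided ideal of operators whose symbol of order zero vanishes on $\Lambda$.
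  Some power $I^m$ annihilates $(\pi_*\calQ)_b$.
  By Weierstrass division, the commutative ring $S/(I^m + \hbar S)$ is generated over $\calO_{B,b}$ by $t$ and the $\xi_i$.
  That is, $S = R_b + \hbar S + I^m$.
  Iterating this and using $\hbar \in I$, we find that $R_b \to S/I^m$ is surjective.
  So every $R_b$-submodule of $(\pi_*\calQ)_b$ is an $S$-submodule.

  Now let $\calP\subset\pi_*\calQ$ be a coherent $R$-submodule.
  Take finitely many local generators of $\calP$ over $\calO_B$.
  By the previous paragraph, the $\calE(0)$-submodule of $\calQ$ that they generate has direct image $\calP$.
  Its preimage in $\hbar^{-k}\calN$ is the required lattice.
\end{proof}

\section{Open-closed decomposition for $R$-modules}
Let $A$ be a ring with an idempotent $e$.
In the recollement used in~\cite{bap}, the open restriction of an $A$-module $Q$ is $j^*Q = eQ$, with right adjoint $j_* = \Hom_{eAe}(eA,-)$.
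The closed part $i^!Q$ is the kernel of $Q \to j_*j^*Q$, and intermediate extensions are images inside modules of the form $j_*(-)$.
This section sets up the counterparts of these operations for $R$.

We keep an adapted chart, and shrink it so that $\calM$ has a lattice $\calN$.

\subsection{Restriction to the generic point}
For $b\in B$, let $O_b = \calO_{B,b}$, and let $F_b$ be its field of fractions.
The ring $R_b$ acts on any module $Q$ by differential operators over $O_b$.
So it also acts on $j^*Q = F_b\otimes_{O_b}Q$.
The right adjoint $j_*$ is restriction of scalars, and $i^!Q$ is the $O_b$-torsion submodule of $Q$.

We apply $j^*$ to all the truncations of $\calN$ at once.
Set
\[
  \wh N_b = \varprojlim_k \pi_*(\calN/\hbar^k\calN)_b,\qquad \wh M_b = \wh N_b[\hbar^{-1}].
\]
Then $\wh N_b$ is a finitely generated $O_b\ps{\hbar}$-module on which $\hbar$ is injective, and $\wh M_b$ does not depend on $\calN$.
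Set
\[
  N_b = F_b\ps{\hbar}\otimes_{O_b\ps{\hbar}}\wh N_b,\qquad V_b = N_b[\hbar^{-1}].
\]
The ring $F_b\ps{\hbar}$ is the completed localisation of $O_b\ps{\hbar}$ at the prime $(\hbar)$, so it is flat.
Hence $N_b$ is free of finite rank, and for every $k \in \bbZ$ we have
\begin{equation}\label{eq:generic}
  V_b/\hbar^kN_b = j^*\bigl(\pi_*(\calM/\hbar^k\calN)_b\bigr).
\end{equation}

\begin{definition}
  Let $F$ be a field with commuting derivations $\partial_1,\ldots,\partial_n$ whose field of constants is $\bbC$.
  A \emph{connection} over $F\ls{\hbar}$ is a finite-dimensional $F\ls{\hbar}$-vector space with commuting operators $\theta,\partial_1,\ldots,\partial_n$ that satisfy the Leibniz rule for $\hbar\partial_\hbar,\partial_1,\ldots,\partial_n$ respectively.
  We let $t = \hbar(\theta+\frac12)$ and $\xi_i = \hbar\partial_i$ act on it.
\end{definition}
Thus $V_b$ is a connection over $F_b\ls{\hbar}$.
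These connections have a common origin as $b$ varies.

\begin{lemma}\label{lem:spread}
  After shrinking $B$ to a polydisc around any given point, there are sections $v_1,\ldots,v_r$ of $\pi_*\calN$ with the following properties.
  \begin{compactenum}[(1)]
  \item They form a basis of $N_b$ for all $b$, and a basis of $\wh N_b$ for all $b$ outside a hypersurface.
  \item The matrices of $\theta$ and $\partial_i$ in this basis have entries in $F\ls{\hbar}$, where $F$ is the field of fractions of $\calO(B)$, and they do not depend on $b$.
  \end{compactenum}
\end{lemma}
\begin{proof}
  By coherence, we may choose the $v_i$ so that $\calO_B^r\to\pi_*(\calN/\hbar\calN)$ is injective, with cokernel killed by some non-zero $g\in\calO(B)$.
  By induction on $k$, the map
  \[
    (\calO_B[\hbar]/\hbar^k)^r\to\pi_*(\calN/\hbar^k\calN)
  \]
  is injective, with cokernel killed by $g^k$.
  This gives (1).
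  It also shows that every global section of $\pi_*\calN$ has coordinates in $\calO(B)[g^{-1}]\ps{\hbar}$.
  Applying this to $tv_j$ and $\xi_iv_j$ gives (2).
\end{proof}
We obtain a connection $V = \bigoplus_i F\ls{\hbar}v_i$ with $V_b = F_b\ls{\hbar}\otimes V$ for all $b \in B$.
The submodule $N = \bigoplus_i F\ps{\hbar}v_i$ is stable under $t$ and the $\xi_i$.

\subsection{The closed part}
\begin{lemma}\label{lem:closed}
  Locally on $B$, we may choose $\calN$ so that $\pi_*(\calM/\calN)$ is torsion-free over $\calO_B$.
\end{lemma}
\begin{proof}
  Start with any $\calN$, and fix $b\in B$.
  We first check that $\wh M_b$ is torsion-free over $O_b\ls{\hbar}$.
  Its torsion submodule is finitely generated and stable under the $\partial_i$.
  So the annihilator of this submodule is a non-zero ideal stable under the $\partial_i$.
  Differentiating a non-zero element of the ideal suitably, we obtain one whose leading coefficient is a unit of $O_b$.
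  Such an element is invertible, so the torsion submodule is zero.

  Therefore $\wh N_b$ is a finitely generated torsion-free module over the normal domain $O_b\ps{\hbar}$.
  The intersection of its localisations at the primes of height one is its double dual, which is finitely generated.
  Suppose that $m \in \wh M_b$ is $O_b$-torsion modulo $\wh N_b$.
  Then $m$ lies in the localisation at $(\hbar)$.
  It also lies in the localisations at the other primes of height one, because $\hbar$ is invertible there.
  We conclude that the torsion submodule of $\wh M_b/\wh N_b = \pi_*(\calM/\calN)_b$ is killed by some power $\hbar^k$.

  The torsion subsheaf of $\pi_*(\hbar^{-k}\calN/\calN)$ is a coherent $R$-submodule.
  Let $\calN_1$ be the lattice that corresponds to it under Proposition~\ref{prop:dictionary}.
  Then $\pi_*(\calM/\calN_1)_b$ is torsion-free.
  So the coherent sheaf $\pi_*(\hbar^{-1}\calN_1/\calN_1)$ is torsion-free at $b$, and hence on a neighbourhood of $b$.
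  The sheaf $\pi_*(\calM/\calN_1)$ is a union of iterated extensions of this one, so it is torsion-free on the same neighbourhood.
\end{proof}

\subsection{Intermediate extension of lattices}
Choose $\calN$ as in Lemma~\ref{lem:closed}, and then $B$ and $V$ as in Lemma~\ref{lem:spread}.

\begin{proposition}\label{prop:extension}
  Let $L \subset V$ be an $F\ps{\hbar}$-lattice that is stable under $t$ and the $\xi_i$, and put $L_b = F_b\ps{\hbar}\otimes L$.
  There is a pure lattice $\calL$ in $\calM$ such that for every $b \in B$,
  \[
    (\pi_*\calL)_b = \ker\bigl((\pi_*\calM)_b\to V_b/L_b\bigr).
  \]
\end{proposition}
In other words, $\pi_*(\calM/\calL)_b$ is the image of $(\pi_*\calM)_b$ in $j_*(V_b/L_b)$.
We call $\calL$ the \emph{intermediate extension} of $L$.
\begin{proof}
  Choose $k$ with $\hbar^kN\subset L\subset\hbar^{-k}N$, and let $\calQ = \hbar^{-k}\calN/\hbar^k\calN$.
  By~\eqref{eq:generic} and the choice of $\calN$, the kernel in the statement lies between the stalks of $\pi_*\hbar^k\calN$ and $\pi_*\hbar^{-k}\calN$.

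  Clearing denominators, choose an $F$-basis of $L/\hbar^kN$ consisting of $\calO(B)$-linear combinations of the $\hbar^jv_i$.
  It generates a coherent subsheaf $\calP_0\subset\pi_*\calQ$.
  Let $\calP$ be the preimage of the torsion subsheaf of $\pi_*\calQ/\calP_0$.
  Then $\calP$ is coherent, and by~\eqref{eq:generic} its stalk at $b$ is the preimage of $L_b/\hbar^kN_b$.
  In particular, $\calP$ is an $R$-submodule.
  Proposition~\ref{prop:dictionary} now gives a lattice $\calL$ with the required stalks.

  It remains to prove purity.
  Take a local section of $\calM/\calL$ near $q\in\Lambda$ with nowhere dense support.
  Extending by zero near the other points of the fibre, we get a section of some $\pi_*(\hbar^{-l}\calL/\calL)$ near $\pi(q)$.
  Its support is nowhere dense in $B$, since $\pi$ is finite.
  This coherent sheaf is torsion-free, as its stalks embed in $V_b/L_b$.
  So the section is zero.
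\end{proof}

\section{Comparisons between charts}
We now single out a family of lattices in $V$, and take their intermediate extensions.
Most of the section is devoted to proving that different charts give the same result.
The outcome is Theorem~\ref{thm:main}.

\subsection{The order filtration of a connection}\label{subsec:connections}
Let $V$ be a connection over $F\ls{\hbar}$.
We use the Levelt--Turrittin theorem~\cite{lev} in the following form.
There are a finite extension $K$ of $F$, a root $\eps = \hbar^{1/d}$, and a basis $w_1,\ldots,w_r$ of $\wt V = K\ls{\eps}\otimes V$ in which $\theta$ has the matrix
\[
  \Theta = \diag(\lambda_1,\ldots,\lambda_r) + C.
\]
Here $\lambda_j\in K[\eps^{-1}]$, and $C$ is a nilpotent complex matrix that commutes with the diagonal term.
We call this a \emph{Jordan basis}.
Write
\[
  \lambda_j = \hbar\partial_\hbar(\phi_j) + \alpha_j,\qquad \phi_j\in\eps^{-1}K[\eps^{-1}],\quad \alpha_j\in K.
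\]
The basis is \emph{reduced} if no two distinct $\lambda_j$ differ by an element of $\frac1d\bbZ$.
Any Jordan basis becomes reduced after multiplying its elements by powers of $\eps$.
Let $\val$ be the valuation on $K\ls{\eps}$ with $\val(\hbar) = 1$.

The following fact is seen by looking at lowest terms.
\begin{itemize}
\item[$(*)$] For $\mu\in K[\eps^{-1}]$, the operator $\hbar\partial_\hbar - \mu$ on $K\ls{\eps}$ is injective unless $\mu = k/d$ for an integer $k$.
  In that case its generalised kernel is $K\eps^k$.
\end{itemize}

\begin{lemma}\label{lem:flat}
  The $\alpha_j$ are complex numbers.
  In a reduced Jordan basis, the matrix of $\partial_i$ is $\diag(\partial_i\phi_j) + G_i$, where $G_i$ has entries in $K$ and commutes with both $C$ and $\diag(\lambda_j)$.
\end{lemma}
\begin{proof}
  We may assume that the basis is reduced.
  Let $H$ be the matrix of $\partial_i$.
  The relation $[\theta,\partial_i]=0$ reads $\hbar\partial_\hbar H + [\Theta,H] = \partial_i\Theta$.
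  Divide the matrices into blocks according to the values of the $\lambda_j$.
  Since $[C,-]$ is nilpotent, $(*)$ shows that the off-diagonal blocks of $H$ vanish.
  On the block with eigenvalue $\lambda$, the coefficient of $\eps^k$ gives
  \[
    \tfrac{k}{d}H^{(k)} + [C,H^{(k)}] = \partial_i\lambda^{(k)}.
  \]
  For $k\neq0$, the only solution is the scalar $H^{(k)} = \frac dk\partial_i\lambda^{(k)}$.
  For $k=0$, taking the trace gives $\partial_i\lambda^{(0)}=0$, and then $[C,H^{(0)}]=0$.
  Finally, the constants of $K$ are algebraic over $\bbC$, so $\lambda^{(0)}\in\bbC$.
\end{proof}

\begin{definition}\label{def:order}
  The \emph{order} of an element of $\wt V$ is
  \[
    \ord\Bigl(\sum_j f_jw_j\Bigr) = \max_j\bigl(-\val(f_j) - \re\alpha_j\bigr).
  \]
  For $a\in\bbR$, let $V^{\leq a}$ be the $F\ps{\hbar}$-lattice of elements of $V$ of order at most $a$.
\end{definition}

\begin{lemma}\label{lem:order}\
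  \begin{compactenum}[(1)]
  \item The order does not depend on $K$, $d$ or the Jordan basis.
    Morphisms of connections do not increase it, and injective morphisms preserve it.
  \item If $F_1$ is a differential extension of $F$ with constants $\bbC$, then $(F_1\ls{\hbar}\otimes V)^{\leq a} = F_1\ps{\hbar}\otimes V^{\leq a}$.
  \item If $V$ has a lattice $N$ stable under $t$, then each $V^{\leq a}$ is stable under $t$ and the $\xi_i$.
    If moreover $t$ is nilpotent on $N/\hbar N$, then $\val(\phi_j)>-1$ for all $j$.
  \end{compactenum}
\end{lemma}
\begin{proof}
  (1) For $\lambda\in K[\eps^{-1}]$, let $W_\lambda\subset\wt V$ be the generalised kernel of $\theta-\lambda$.
  Then $W_{\lambda+k/d} = \eps^kW_\lambda$.
  By $(*)$, we have
  \[
    \wt V = \bigoplus_\lambda K\ls{\eps}\otimes_K W_\lambda,
  \]
  where $\lambda$ runs over any set of representatives modulo $\frac1d\bbZ$.
  The formula in Definition~\ref{def:order} gives the same answer for all choices of representatives and of $K$-bases of the $W_\lambda$.
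  It is also unchanged on enlarging $K$ and $d$.
  A morphism preserves the spaces $W_\lambda$.
  If it is injective, then it sends a basis of $W_\lambda$ to part of a basis.

  (2) We may take $K$ to be Galois over $F$.
  By (1), the lattice $(K\ls{\hbar}\otimes V)^{\leq a}$ is Galois-stable.
  So the claim holds for $F_1 = K$, by Galois descent.
  It also holds when $K = F$, since a Jordan basis remains one over $F_1$, and intersections commute with the flat extension $F\ps{\hbar}\to F_1\ps{\hbar}$.
  In general, these two cases show that the two sides agree after extending scalars to a compositum of $K$ and $F_1$.
  Hence they agree.

  (3) Suppose that $\phi_j\neq0$, and choose $w\neq0$ with $\theta w = \lambda_jw$.
  By induction, $t^mw = f_mw$ with $\val(f_m) = m(1+\val\phi_j)$.
  If $t$ preserves a lattice, then this sequence is bounded, so $\val(\phi_j)\geq-1$.
  If $t$ is nilpotent on $N/\hbar N$, then the sequence tends to zero, so the inequality is strict.
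  Stability under $t$ and $\xi_i$ now follows from the matrix $\Theta$ and Lemma~\ref{lem:flat}.
\end{proof}

Return to a holonomic module $\calM$ in an adapted chart.
By Lemma~\ref{lem:order}(3), we may apply Proposition~\ref{prop:extension} to $V^{\leq a}$.
Let $\calM^{\leq a}$ be the resulting pure lattice.
By Lemma~\ref{lem:order}(2), a germ at $b$ lies in $\pi_*\calM^{\leq a}$ exactly when its image in $V_b$ has order at most $a$.

The module $\wh M_b$ and the connection $V_b$ are direct sums of pieces $\wh M_q$ and $V_q$, indexed by $q\in\pi^{-1}(b)$.
The corresponding idempotents preserve the filtration, by Lemma~\ref{lem:order}(1).
Therefore
\begin{equation}\label{eq:stalk}
  \calM^{\leq a}_q = \{m\in\calM_q\mid\text{the image of $m$ in $V_q$ has order at most $a$}\}.
\end{equation}
This depends only on the germs at $q$ of the module and the chart.
In particular, $\calM^{\leq a}$ is well-defined on the whole chart.

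\subsection{A local model}\label{subsec:model}
Call an adapted chart \emph{straight} if $\Lambda$ is given in it by $t=\xi=0$.
Fix such a chart and a point $q\in\Lambda$.
We identify $\Lambda$ with $B$, and write $O = O_q$.
Let $I\subset\calE(0)_q$ be the ideal of operators whose symbol of order zero vanishes on $\Lambda$.

Grade $R_q$ by placing $\hbar$, $t$ and the $\xi_i$ in degree one, and let $\wh R$ be the completion for this grading.
Taylor expansion of total symbols along $\Lambda$ identifies $\wh R$ with the $I$-adic completion of $\calE(0)_q$.
Each $\calN_q/\hbar^k\calN_q$ is killed by a power of $I$, so $\wh R$ acts on $\wh M_q$.
Neither $\wh R$ nor $\wh M_q$ depends on the chart.

For $d\geq1$, let $E_0 = \bigoplus_{0\leq j<d}\wh R\,\eps^j$.
Here $\eps^d=\hbar$, the element $\eps$ commutes with $O$ and the $\xi_i$, and $[t,\eps] = \hbar\eps/d$.
Let $E = E_0[\eps^{-1}]$.
The graded ring of the $\eps$-adic filtration on $E$ is the commutative domain $O\ps{t,\xi}[\eps^{\pm1}]$.
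Set
\[
  \wt M = E\otimes_{\wh R}\wh M_q = O\ls{\eps}\otimes_{O\ls{\hbar}}\wh M_q.
\]

Let $\phi\in\eps^{-1}O[\eps^{-1}]$ satisfy $\val(\phi)>-1$, and let $s$ and $c$ be indeterminates.
Let $P = P(\phi)$ be the free $O[s,c]\ls{\eps}$-module on one generator $u$, with
\[
  \theta u = (s\,\hbar\partial_\hbar\phi + c)u,\qquad \partial_iu = s(\partial_i\phi)u,
\]
extended by the Leibniz rule.
One may think of $u$ as $\exp(s\phi)\hbar^c$.
Let $P_0 = O[s,c]\ps{\eps}u$.
Since $\val(\phi)>-1$, the operators $t$ and $\xi_i$ send $\eps^kP_0$ into $\eps^{k+1}P_0$.
So the action extends by continuity, making $P$ an $E$-module in which $P_0$ is stable under $E_0$.
For $\alpha\in\bbC$ and $m\geq1$, set
\[
  P(\phi,\alpha,m) = P/(s-1,(c-\alpha)^m)P.
\]

\begin{lemma}\label{lem:model}
  For every $q$ in a dense subset of $\Lambda$, there is some $d$ for which the $E$-module $\wt M$ is a finite direct sum of modules $P(\phi,\alpha,m)$.
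\end{lemma}
\begin{proof}
  Take $B$ and $V$ as in Lemma~\ref{lem:spread}, and choose a reduced Jordan basis.
  The operator $t$ is nilpotent on $N/\hbar N$ because the chart is straight.
  So $\val(\phi_j)>-1$ for all $j$.

  Write $K = F(y)$, where the minimal polynomial of $y$ has coefficients in $\calO(B)$.
  Wherever its discriminant is non-zero, a holomorphic root gives an embedding of differential fields $K\to F_q$.
  Consider the coefficients of the $\phi_j$, of the $G_i$, of the change of basis from $(v_j)$ to $(w_j)$, and of its inverse.
  These are countably many elements of $K$.
  They all lie in $O_q$ provided that $q$ avoids countably many hypersurfaces.
  By Baire's theorem and Lemma~\ref{lem:spread}(1), there is a dense set of such $q$ for which $(w_j)$ is a basis of $\wt M$ over $O\ls{\eps}$.

  Since the $\partial_i$ commute, the $G_i$ define a flat holomorphic connection near $q$.
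  Its fundamental solution with initial value the identity commutes with $C$ and with $\diag(\lambda_j)$.
  Changing basis by it, we may assume that all $G_i$ vanish.
  Now put $C$ in Jordan form.
  A block of size $m$ with eigenvalue $\lambda_j$ spans a copy of $P(\phi_j,\alpha_j,m)$.
  This identification respects $O$, $\eps$, $t$ and the $\xi_i$, and hence it respects $E$ by continuity.
\end{proof}

\subsection{Independence of the chart}
We mark the objects attached to a second chart with a prime.

\begin{lemma}\label{lem:theta}
  Suppose that two straight charts at $q$ use the same volume form on $X$.
  Then $\theta'-\theta\in\hbar^{-1}I^2$.
\end{lemma}
\begin{proof}
  The principal symbol of $\theta$ is $t\tau$, where $\tau$ is the symbol of $\partial_t$.
  At points of the cone over $\Lambda$, its differential is $\tau\,dt$, which is the canonical one-form there.
  The same holds for $\theta'$.
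  So the symbol of $\hbar(\theta'-\theta)$ vanishes to second order on $\Lambda$, which means that $\hbar(\theta'-\theta)\in I^2+\hbar\calE(0)_q$.
  As $\calE(0)_q = O+I$ and $\hbar\in I$, there is some $\kappa\in O$ with
  \[
    \theta'-\theta\equiv\kappa\pmod{\hbar^{-1}I^2}.
  \]
  The subspace $\hbar^{-1}I^2 = I^2\hbar^{-1}$ is stable under the adjoint.
  The left side is skew-adjoint and the right side is self-adjoint, so both are congruent to zero.
\end{proof}

For regular modules, this lemma suffices to compare the charts.
For irregular ones it does not, since elements of $\hbar^{-1}I^2$ can raise the order as soon as $\val(\phi)<-\frac12$.
We get around this by using the parameter $s$ to deform to the regular case.

\begin{proposition}\label{prop:independence}
  The lattices $\calM^{\leq a}$ defined by two adapted charts agree on their overlap.
\end{proposition}
\begin{proof}
  \emph{Step 1: reduction to the local model.}
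  By Lemma~\ref{lem:dense}, it is enough to compare stalks on a dense subset of $\Lambda$.
  So we may work on a small open set where both $\pi$ and $\pi'$ are isomorphisms.
  In the first chart, $\Lambda$ is then given by $t=f(x)$ and $\xi=-df$.
  The change of coordinates $t\mapsto t-f(x)$ preserves $dx\,dt$, $\calO_B$ and $\hbar$, and replaces $\theta$ by $\theta-f\hbar^{-1}$.
  A Jordan basis remains one, with the same $\alpha_j$, so orders do not change.
  We may thus assume that both charts are straight.

  The two volume forms differ by a factor $g^2$, for an invertible function $g$ on an open subset of $X$.
  Conjugating the second quantisation by $g^{\pm1}$ makes it respect the first adjoint.
  This replaces each of its lattices $\calL$ by $g^{\pm1}\calL=\calL$.
  So we may assume that Lemma~\ref{lem:theta} applies.
  Finally, take $q$ and $d$ as in Lemma~\ref{lem:model} for the first chart.

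  \smallskip
  \emph{Step 2: a root of $\hbar'$.}
  We have $\hbar' = z\hbar$ for a unit $z\in\wh R$.
  The image of $z$ in $\wh R/\hbar\wh R = O\ps{t,\xi}$ has a $d$th root, and conjugation by $\eps$ is trivial modulo $\hbar$.
  Successive approximation in powers of $\hbar$ gives an element $\eps'\in\wh R^\times\eps$ with $\eps'^{\,d}=\hbar'$.

  If $D\in E$ satisfies $\sum_{j=0}^{d-1}\eps'^{\,j}D\eps'^{\,d-1-j}=0$, then $D=0$, as we see in the graded ring.
  This applies to $D = [f,\eps']$ for $f\in O'$, and to $D = [\theta',\eps']-\eps'/d$.
  So $\eps'$ commutes with $O'$, and $[\theta',\eps']=\eps'/d$.
  Moreover $\wt M = \bigoplus_{0\leq j<d}\eps'^{\,j}\wh M_q$.
  Hence
  \[
    \wt M = O'\ls{\eps'}\otimes_{O'\ls{\hbar'}}\wh M_q,
  \]
  compatibly with $\theta'$.
  Orders in both charts can therefore be computed from Jordan bases of $\wt M$.
  It suffices to treat one summand $P(\phi,\alpha,m)$.

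  \smallskip
  \emph{Step 3: the action of $\theta'$ on $P(\phi)$.}
  We have $\eps'^{\,k}P_0=\eps^kP_0$ for all $k$.
  Both $O$ and $O'$ map isomorphically onto $\calE(0)_q/I$, and $I$ kills $P_0/\eps P_0$.
  So $P_0$ is also free on $u$ over $O'[s,c]\ps{\eps'}$.
  Write
  \[
    \theta'u=\beta u,\qquad \beta=\sum_{k\geq-d}\beta_k\eps'^{\,k},\quad \beta_k\in O'[s,c].
  \]
  We claim that $\beta_k$ is independent of $c$ for $k<0$, and that $\beta_0=c$.

  The parameter $c$ enters the action of the generators of $E_0$ only through the term $\hbar c$ in the action of $t$.
  So as an $E_0[s]$-module,
  \[
    P_0/\hbar P_0 = \bbC[c]\otimes_\bbC P_0/(c,\hbar)P_0.
  \]
  The operator $\hbar'\theta'$ lies in $E_0$, and the class of $\hbar'\theta'u$ modulo $\hbar P_0$ determines the $\beta_k$ with $k<0$.
  This proves the first part of the claim.

  Next define an operator $\nabla$ on $P$ by
  \[
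    \nabla(fu) = (\partial_sf+\phi f)u\qquad\text{for }f\in O[s,c]\ls{\eps}.
  \]
  It is continuous, and it commutes with $O$, $c$, $\eps$, $\theta$ and the $\partial_i$.
  Hence it commutes with all of $E$, and in particular with $O'$, $\eps'$ and $\theta'$.
  Also $[\nabla,s]=1$.
  Write $\nabla u=\gamma u$ with $\gamma\in O'[s,c]\ls{\eps'}$.
  The equation $\nabla\theta'u=\theta'\nabla u$ becomes
  \[
    \partial_s\beta = \hbar'\partial_{\hbar'}\gamma.
  \]
  The right side has no constant term in $\eps'$.
  So $\beta_0$ is independent of $s$, and we may compute it at $s=0$.
  There we have $IP_0\subset\hbar P_0$, and so $\hbar^{-1}I^2P_0\subset\hbar P_0$.
  Lemma~\ref{lem:theta} then gives $\theta'u\equiv\theta u=cu$ modulo $\hbar P_0$.
  Thus $\beta_0=c$, which proves the claim.

  \smallskip
  \emph{Step 4: comparison of orders.}
  Pass to $P(\phi,\alpha,m)$, and let $\overline P_0$ be the image of $P_0$.
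  Let $\nu=c-\alpha$, so that $\nu^m=0$.
  Set
  \[
    u' = \exp\Bigl(-\sum_{k>0}\tfrac dk\beta_k\eps'^{\,k}\Bigr)u.
  \]
  By Step 3, we have $\theta'u'=(\lambda'+\nu)u'$, where $\lambda'\in O'[\eps'^{-1}]$ has constant term $\alpha$.
  So the elements $\nu^ju'$ with $0\leq j<m$ form a Jordan basis for the second chart, and they span $\overline P_0$ over $O'\ps{\eps'}$.
  The elements $\nu^ju$ form a Jordan basis for the first chart with the same constant term $\alpha$, and they span $\overline P_0$ over $O\ps{\eps}$.
  In both charts, an element of $\eps^k\overline P_0\setminus\eps^{k+1}\overline P_0$ therefore has order $-k/d-\re\alpha$.
  By~\eqref{eq:stalk}, the two lattices have the same stalk at $q$.
\end{proof}

\subsection{The canonical lattices}
\begin{theorem}\label{thm:main}
  Let $\calE$ be the ring of convergent or of formal microdifferential operators.
  Every holonomic $\calE$-module $\calM$ on an open subset of $\dot T^*X$ or of $P^*X$ has a global lattice.
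  More precisely, it has a canonical increasing filtration $(\calM^{\leq a})_{a\in\bbR}$ with the following properties.
  \begin{compactenum}[(1)]
  \item Each $\calM^{\leq a}$ is a pure lattice, and $\calE(k)\calM^{\leq a}=\calM^{\leq a+k}$ for all $k\in\bbZ$.
  \item The filtration commutes with restriction to open subsets, and every morphism of holonomic modules preserves it.
  \item If $\calM_1\subset\calM$ is a coherent submodule, then $\calM_1^{\leq a}=\calM_1\cap\calM^{\leq a}$.
  \end{compactenum}
\end{theorem}
\begin{proof}
  First work on $P^*X$.
  By Lemma~\ref{lem:charts}, the support is covered by adapted charts.
  By Proposition~\ref{prop:independence}, the pure lattices defined in these charts glue.
  Multiplication by $\hbar$ lowers orders by one, which gives (1).
  Properties (2) and (3) follow from~\eqref{eq:stalk} and Lemma~\ref{lem:order}(1).

  A holonomic module on an open subset of $\dot T^*X$ is locally a pullback from $P^*X$.
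  By (2), the pulled-back filtrations agree on overlaps.
\end{proof}

\section{Application to the codimension-three conjecture}
Let $U\subset\dot T^*X$ be open, and let $\Lambda$ now be any closed Lagrangian analytic subset of $U$.
Let $Y\subset\Lambda$ be a closed analytic subset of codimension at least three in $\Lambda$, and let $j\colon U\setminus Y\to U$ be the inclusion.
We recall the theorem of Kashiwara and Vilonen, which covers both the convergent and the formal ring.

\begin{theorem}[{\cite[Theorems 1.2 and 1.4, and Section 2]{kv}}]\label{thm:kv}\
  \begin{compactenum}[(1)]
  \item Suppose that a holonomic $\calE$-module on $U\setminus Y$ is supported in $\Lambda\setminus Y$ and has a lattice on $U\setminus Y$.
    Then it extends to a holonomic module on $U$ supported in $\Lambda$.
  \item For every holonomic module $\calM$ on $U$ supported in $\Lambda$, the map $\calM\to j_*j^{-1}\calM$ is an isomorphism.
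  \end{compactenum}
\end{theorem}

We can now drop the hypothesis on lattices.
\begin{theorem}\label{thm:codim-three}
  Restriction is an equivalence from the category of all holonomic $\calE$-modules on $U$ supported in $\Lambda$ to the category of all holonomic $\calE$-modules on $U\setminus Y$ supported in $\Lambda\setminus Y$.
  The inverse equivalence is $j_*$, and it satisfies $(j_*\calM)^{\leq a}=j_*(\calM^{\leq a})$.
\end{theorem}
\begin{proof}
  By Theorem~\ref{thm:main}, every holonomic module on $U\setminus Y$ has a lattice.
  So restriction is essentially surjective by Theorem~\ref{thm:kv}(1).
  By Theorem~\ref{thm:kv}(2) and adjunction, it is fully faithful with inverse $j_*$.

  The inclusion $(j_*\calM)^{\leq a}\subset j_*(\calM^{\leq a})$ holds because the filtration commutes with restriction.
  A section of the quotient is supported in $Y$, so it vanishes by purity.
\end{proof}

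\section{Further observations and questions}

\subsection{Deformation quantisation modules}
Let $\wh{\mathcal W}$ be the standard deformation quantisation of a cotangent bundle, with the central parameter $\hbar$ inverted~\cite{ks}.
Holonomic modules and lattices are defined for it just as for $\calE$.
Petit~\cite{pet} proved the analogue of Theorem~\ref{thm:kv} in this setting.
There is no operator $\theta$ here to normalise the order, and in fact the analogues of Theorems~\ref{thm:main} and~\ref{thm:codim-three} both fail.

\begin{proposition}\label{prop:dq}
  Let $r\geq2$.
  There are a closed Lagrangian subvariety $\Lambda\subset T^*\bbC^{3r}$, a subvariety $Y\subset\Lambda$ of codimension at least $r-1$, and a holonomic $\wh{\mathcal W}$-module on $T^*\bbC^{3r}\setminus Y$ with support $\Lambda\setminus Y$ that has no coherent extension across $Y$.
\end{proposition}
\begin{proof}
  Let $\Gamma$ be a smooth plane cubic, and let $Z\subset\bbC^3\otimes\bbC^r$ be the set of non-zero tensors $v\otimes w$ with $[v]\in\Gamma$.
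  This is a closed submanifold of $\bbC^{3r}\setminus\{0\}$.
  Let $\Lambda$ be the closure of its conormal bundle, and let $Y$ be the fibre of $\Lambda$ over the origin.
  Every covector in $Y$ vanishes on $v\otimes\bbC^r$ for some $[v]\in\Gamma$.
  So $\dim Y\leq 2r+1$, while $\dim\Lambda=3r$.

  The $\mathcal D$-module of delta functions along $Z$ gives a holonomic $\wh{\mathcal W}$-module $\calM_0$ with support $\Lambda\setminus Y$.
  It has a lattice $\calN_0$ such that $\calN_0/\hbar\calN_0$ is a line bundle on $\Lambda\setminus Y$.
  Choose a rank-one local system of $\bbC\ls{\hbar}$-vector spaces on $\Gamma$ with monodromy $\hbar$ around some loop.
  Let $\mathbb L$ be its pullback to $\Lambda\setminus Y$, and let $\calM=\calM_0\otimes\mathbb L$.

  Suppose that $\calL$ is a local lattice in $\calM_0$.
  The largest $k$ with $\calL_p\subset\hbar^k\calN_{0,p}$ is a locally constant function of $p\in\Lambda\setminus Y$, by the identity theorem for sections of a line bundle.
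  So a lattice in $\calM$ over an open set determines a locally constant $\bbC\ps{\hbar}$-lattice in $\mathbb L$ over that set.

  If $\calM$ had a coherent extension, then it would have a lattice on $\Omega\setminus Y$ for some neighbourhood $\Omega$ of the origin.
  The chosen loop lifts to $Z$, because $Z\to\Gamma$ is a fibre bundle with connected fibres.
  After scaling, the lift lies in $\Omega$.
  But multiplication by $\hbar$ does not carry any lattice onto itself, which is a contradiction.
\end{proof}

\subsection{Structure of the canonical lattices}
Theorem~\ref{thm:main} attaches to each holonomic module on $P^*X$ the coherent sheaf $\calM^{\leq0}/\calM^{\leq-1}$, which has no embedded components.
Theorem~\ref{thm:codim-three} reduces the classification of holonomic modules to the part of the support of codimension at most two.
These suggest the following questions.
\begin{questions}\
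  \begin{compactenum}[(1)]
  \item For which holonomic modules is $\calM^{\leq0}/\calM^{\leq-1}$ Cohen--Macaulay?
  \item Let $\Lambda$ be the union of the conormal bundles to the flats of a real hyperplane arrangement.
    Fix finitely many exponential factors on each component.
    Are the holonomic modules with these data the finite-dimensional modules over an explicit finitely presented algebra, in the manner of~\cite{bap}?
  \end{compactenum}
\end{questions}

\end{document}
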